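\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cR{{\mathcal R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip=6pt
\parindent=0pt

\title[The Boltzmann equation for an infinitely extended gas]{On moments and global solutions of the hard sphere Boltzmann equation for an infinitely extended gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hard sphere Boltzmann equation in one space variable has a unique global solution for every initial datum bounded by a multiple of $\jb v^{-p}$, $p>6$. No smallness, regularity, periodicity or behavior at spatial infinity is required, so the total mass, energy and relative entropy may all be infinite. Pointwise exponential tails of orders between $1$ and $2$ are propagated. The main step is a moment estimate, with spatial windows that widen with the speed, which shows that energy travels no faster than a power of $\log\|\jb v^pf\|_{L^\infty}$. In three space variables we obtain global DiPerna--Lions solutions for almost every realization of a translation invariant random datum of finite entropy per unit volume.
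\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the high velocity tails of spatially inhomogeneous solutions of the Boltzmann equation, and the global Cauchy problem for a gas that fills an unbounded region and is far from equilibrium everywhere.

For spatially homogeneous solutions the tails are well understood. Povzner's inequality \cite{Po} controls polynomial moments. Its angular averaged form led Bobylev \cite{Bo} to Gaussian moments, and Gamba, Panferov and Villani \cite{GPV} to pointwise Maxwellian bounds; see also \cite{ACGM}. Taskovi\'c, Alonso, Gamba and Pavlovi\'c \cite{TAGP}, whose work is our starting point, propagated exponential tails without angular cutoff by means of Mittag-Leffler moments, and Fournier \cite{Fo} later reached the Gaussian order.

One would like such bounds for large solutions that depend on the position. In general they are known only under a priori assumptions on the macroscopic densities, as in \cite{IMS}. The exception is one space variable, where the interaction functional of Bony \cite{Bn} and Cercignani \cite{Ce} is available. It gave large strong solutions for kernels truncated at small and large relative speeds \cite{BCP,Wy}. Very recently Zhu \cite{Zh} treated true hard spheres. He proved that $\jb v^pf$ stays bounded on finite time intervals, provided that the datum is periodic or has finite relative entropy with respect to one Maxwellian. His constants depend on this total entropy.

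A global hypothesis of this kind is also present in the theory of weak solutions of DiPerna and Lions \cite{DL,DL2}, and in its extension by Lions \cite{Li} to data that approach a given state at infinity. The reason is a moment problem. Velocities are unbounded, and the flux of energy is the third moment, which the conservation laws and the $H$ theorem do not control. If the gas has infinite energy, these laws do not prevent an unlimited amount of it from reaching a bounded region in finite time. For data that are merely bounded in $x$ and not close to equilibrium, we know of no earlier global existence result for hard spheres, even for weak solutions in one variable.

Our main theorem removes the global hypothesis in one space variable. Every datum with $\jb v^pf_0\in L^\infty$, $p>6$, has a unique global solution in the same class, with a bound that depends only on this norm. The proof replaces finite speed of propagation by a moment estimate. Energy moves at a speed that is a power of the \emph{logarithm} of the weighted supremum norm, and entropy moves much more slowly. As a result, too little entropy can gather in one place to sustain a large supremum norm. A bootstrap between local energy and speed of propagation is familiar from the work of Fritz and Dobrushin \cite{FD} on infinite particle systems.

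In three space variables we prove less. When the datum is a translation invariant random field, the energy flux drops out on averaging, and global weak solutions exist almost surely. This is a kinetic counterpart of the homogeneous solutions of Vishik and Fursikov \cite{VF}.

\subsection*{Organization of the paper}
Section \ref{s2} contains the setting, the two main results and the strategy. Section \ref{s3} compares the gain and loss terms on level sets. Section \ref{s4} derives the local estimates for entropy and moments. Theorem \ref{main} is proved in Section \ref{s5} and Theorem \ref{random} in Section \ref{s6}. The Appendix gives the local form of the DiPerna--Lions stability theorem used there.

\section{Preliminaries and main results}\label{s2}

\subsection{The Boltzmann equation}
We consider
\begin{equation}\label{BE}
\partial_tf+v_1\partial_xf=Q(f,f),\qquad f(0)=f_0,\qquad x\in\R,\ v\in\R^3 .
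\end{equation}
Here $Q(f,f)=Q^+(f,f)-f\nu_f$, with
\[
Q^+(g,h)(v)=\iint|u|\,g(v')h(v'_*)\,d\sigma\,dv_*,\qquad \nu_g(v)=\int|u|\,g(v_*)\,dv_*,
\]
\[
u=v-v_*,\qquad v'=\tfrac12(v+v_*+|u|\sigma),\qquad v'_*=\tfrac12(v+v_*-|u|\sigma).
\]
The measure $d\sigma$ is the uniform probability on $S^2$. The form $Q^+$ is symmetric. As $\sigma$ varies, the component $v'_1$ is uniformly distributed on an interval of length $|u|$.

With the usual abbreviations and $\Delta\psi=\psi'+\psi'_*-\psi-\psi_*$, the weak formulation reads
\begin{equation}\label{weak}
\int Q(f,f)\psi\,dv=\iint_{|v_*|\le|v|}ff_*|u|\int\Delta\psi\,d\sigma\,dv\,dv_* .
\end{equation}
The entropy dissipation is
\[
D(f)=\frac14\iiint|u|(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\sigma\,dv\,dv_*\ge0 .
\]
We also use Carleman's representation in polar coordinates (see \cite[(4.1)]{Zh}). With surface measure $d\omega$ and arc length $de$,
\begin{equation}\label{carl}
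Q^+(g,h)(v)=\frac1\pi\int_{S^2}\int_{S^2\cap\omega^\perp}I_g(\omega)I_h(e)\,de\,d\omega,\qquad I_g(\omega)=\int_0^\infty s\,g(v+s\omega)\,ds .
\end{equation}
The measure $de\,d\omega$ is symmetric in $(\omega,e)$.

\subsection{Moments and solutions}
We write $\jb v=(1+|v|^2)^{1/2}$ and
\[
\|f\|_p=\operatorname*{ess\,sup}_{x,v}\jb v^p|f|,\qquad \cE(t,x)=\int\jb v^2f\,dv,\qquad f_{[\lambda]}=\big(f-\lambda\jb v^{-p}\big)_+ .
\]

\begin{definition}
Let $p>6$. A bounded solution of \eqref{BE} is a function $f\ge0$ such that $\|f(t)\|_p$ is bounded on finite time intervals and \eqref{BE} holds in integrated form along almost every characteristic.
\end{definition}

For $x\in\R^3$ the transport operator is $\partial_t+v\cdot\nabla_x$. We then set $f^\sharp(t,x,v)=f(t,x+tv,v)$ and
\[
\cH(f)=\int\Big(f\log\frac f\mu-f+\mu\Big)dv,\qquad\mu=e^{-|v|^2}.
\]

\begin{definition}
A DiPerna--Lions solution is a function $f\ge0$ such that $\cE$ is locally integrable on $[0,\infty)\times\R^3$ and, almost everywhere,
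\begin{equation}\label{mild}
f^\sharp(t)=f_0\,e^{-\int_0^t\nu_f^\sharp}+\int_0^tQ^+(f,f)^\sharp(s)\,e^{-\int_s^t\nu_f^\sharp}\,ds .
\end{equation}
\end{definition}

This exponential form is equivalent to the renormalized formulation \cite{DL}.

\subsection{The main results}

\begin{theorem}[Global solutions and propagation of tails]\label{main}
Let $p>6$, and let $f_0\ge0$ be measurable on $\R\times\R^3$ with $\|f_0\|_p<\infty$.
\begin{itemize}
\item[(a)] Equation \eqref{BE} has a unique global bounded solution. There is $C$, depending only on $p$ and $\|f_0\|_p$, such that
\begin{equation}\label{bound}
\|f(t)\|_p\le C\exp(t^{12})\qquad\text{for all }t\ge0 .
\end{equation}
\item[(b)] If $f_0\le B_0e^{-\alpha_0\jb v^s}$ with $\alpha_0>0$ and $1\le s\le2$, then for every $T$ there are $B,\alpha>0$ such that $f\le Be^{-\alpha\jb v^s}$ on $[0,T]\times\R\times\R^3$.
\end{itemize}
\end{theorem}

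\begin{theorem}[Random data in three variables]\label{random}
Let $f_0\ge0$ be a random element of $L^1_{loc}(\R^3_x;L^1(\R^3_v))$ whose law is invariant under translations in $x$. Suppose that $\mathbb E\int_{[0,1]^3}\cH(f_0)\,dx<\infty$. Then almost surely there is a global DiPerna--Lions solution with datum $f_0$ such that $\int_0^\infty\!\int e^{-t-|x|}\cH(f)\,dx\,dt<\infty$.
\end{theorem}

\begin{remark}
Theorem \ref{main} has the same velocity threshold $p>6$ as \cite{Zh}. It covers almost periodic data, and data with infinitely many jumps of any bounded strength and vacuum intervals of any length. We have not optimized the exponent $12$. Part (b) bounds the exponential and Mittag-Leffler moments of order $s$ uniformly in $x$.
\end{remark}

\begin{remark}
Theorem \ref{random} applies to local Maxwellians whose bulk velocity is a stationary Gaussian field. It also applies to quasi-periodic data $F(\vartheta+Kx,v)$ for almost every phase $\vartheta\in\mathbb T^n$, if $\cH(F)\in L^1(\mathbb T^n)$. It asserts neither uniqueness nor conservation of energy.
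\end{remark}

\begin{remark}
We do not treat the non-cutoff kernels of \cite{TAGP}. Inverse power laws have kinetic factor $|u|^\gamma$ with $\gamma<1$. For these, even in one variable, the interaction estimate is supercritical at small relative speeds (see the end of \cite{Zh}), and our argument does not overcome this. Deterministic non-decaying data in three variables also remain open.
\end{remark}

\subsection{A strategy for proving Theorem \ref{main}}\label{strategy}
Call a bounded solution \emph{admissible} if it is periodic in $x$, all the norms $\|f(t)\|_{p'}$ are locally bounded in time, and $f_0\ge c\,e^{-|v|^2}$ for some $c>0$. The last property and the bound on $\nu_f$ imply $|\log f|\le C\jb v^2$ on finite time intervals. These properties serve only to make the integrals below finite and to justify the local entropy identity. The heart of the paper is an estimate that is independent of the period.

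\begin{proposition}\label{apriori}
Let $p>6$ and $A\ge1$. There is $\Lambda_0=\Lambda_0(p,A)$ such that every admissible solution with $\|f_0\|_p\le A$ satisfies
\[
\sup_{t\le T}\|f(t)\|_p\le\exp\max\{\Lambda_0,T^{12}\}\qquad\text{for all }T\ge1 .
\]
\end{proposition}

We argue by contradiction. Put $M=\sup_{t\le T}\|f(t)\|_p$ and $\Lambda=\log M$, and assume that
\begin{equation}\label{standing}
\Lambda\ge\Lambda_0,\qquad 1\le T\le\Lambda^{1/12}.
\end{equation}
We use two lengths and two speeds:
\begin{equation}\label{scales}
R=\Lambda^{3/2},\qquad L=\Lambda^{7/8},\qquad W=\Lambda^{4/3},\qquad U=R/T .
\end{equation}

The first step shows that the energy in an interval of length $R$ stays of order $R$. A particle faster than $W$ is slowed down by the rest of the gas unless it meets another fast particle. Since its velocity is random after each collision, the chance of such a meeting is of order $\Lambda R/W^2\ll1$. Hence almost no energy reaches the speed $U$.

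The second step shows that the entropy in an interval of length $L$ is $o(\Lambda)$. Thus the part of the gas where $\jb v^pf\gtrsim\sqrt M$ has small mass in each such interval.

In the third step an interaction estimate turns this smallness into decay of the level sets at an arbitrary power rate. The particles near the top level are then too few to sustain it, which contradicts the definition of $M$.

Until Proposition \ref{apriori} is proved, constants $C,c>0$ depend only on $p$ and $A$, and $\Lambda_0$ is taken as large as needed. Identities in which a sign function of position is differentiated are justified by mollifying it, since $f$ is bounded.

\section{A gain--loss lemma on level sets}\label{s3}

In this section $t$ and $x$ are fixed. The first lemma refines \cite[Lemma 4.1]{Zh} and follows its proof. What we add is that only the part of $f$ near its upper bound enters the flux term.

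\begin{lemma}\label{gain}
Let $p>6$. There are $\eta\in(0,1/8)$ and $C$ such that, whenever $0\le f\le\lambda\jb\cdot^{-p}$,
\begin{equation}\label{gainloss}
\jb v^pQ^+(f,f)(v)\le\lambda\Big((1-4\eta)\nu_f(v)+C\,h[f_{[\eta\lambda]}](v)\Big),
\end{equation}
where $h[F](v)=\int_{\jb w\ge\eta\jb v}|v_1-w_1|F(w)\,dw$. In particular $Q^+(f,f)\le C\lambda^2\jb v^{1-p}$.
\end{lemma}

\begin{proof}
Fix $v$ and $\delta\in(0,1/2)$. Let $F(w)=f(w)1_{\jb w\ge\delta\jb v}$, so that
\[
Q^+(f,f)\le2Q^+(f-F,f)+Q^+(F,F).
\]
Suppose $\jb{v+s\omega}<\delta\jb v$ and $e\perp\omega$. Then $s\ge(1-\delta)\jb v$ and $|v\cdot e|\le\delta\jb v$. Hence $\jb{v+re}^2\ge(1-\delta)(\jb v^2+r^2)$, and
\[
I_f(e)\le\frac{\lambda\jb v^{2-p}}{(p-2)(1-\delta)^{p/2}}\le\frac{c_\delta}4\,\lambda s^2\jb v^{-p},\qquad c_\delta=\frac4{(p-2)(1-\delta)^{p/2+2}} .
\]
By \eqref{carl}, $2Q^+(f-F,f)\le c_\delta\lambda\jb v^{-p}\nu_{f-F}$. Since $p>6$, we can fix $\delta$ with $c_\delta<1$.

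For bounded $g\ge0$ let $J_g(\omega)=\int_0^\infty s^3g(v+s\omega)\,ds$. Then
\[
\int J_g\,d\omega=\nu_g,\qquad \int|\omega_1|J_g\,d\omega=\int|v_1-w_1|g\,dw,\qquad I_g^2\le\|g\|_{L^\infty}J_g .
\]
The inequality follows by writing $I_g^2$ as twice an integral over $r<s$. By Cauchy--Schwarz, any two such functions satisfy
\[
Q^+(g,\tilde g)\le2\big(\|g\|_{L^\infty}\|\tilde g\|_{L^\infty}\nu_g\nu_{\tilde g}\big)^{1/2}.
\]
Let $b=\lambda\delta^{-p}\jb v^{-p}$, $a\in(0,1/2)$ and $G=F_{[a\lambda]}$. Since $F\le b$ and $F-G\le ab$,
\[
Q^+(F,F)\le2Q^+(F-G,F)+Q^+(G,G)\le4\sqrt a\,b\,\nu_F+\frac b\pi\iint\sqrt{J_G(\omega)J_G(e)}\,de\,d\omega .
\]
If $|\omega_1|<a$, the set of unit vectors $e\perp\omega$ with $|e_1|<a$ has length at most $Ca$. So the pairs with $|\omega_1|,|e_1|<a$ contribute at most $Ca\nu_F$ to the last integral. The other pairs contribute at most $C(a^{-1}\nu_F\int|v_1-w_1|G\,dw)^{1/2}$. Therefore
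\[
Q^+(F,F)\le Cb\Big(\sqrt a\,\nu_F+a^{-2}\int|v_1-w_1|G\,dw\Big).
\]
Choose $a$ with $C\delta^{-p}\sqrt a\le1/2$, and then $\eta<\min\{\delta,a,1/8,(1-c_\delta)/4\}$.
\end{proof}

The next lemma applies at every level, and not only at the top one. Let $\kappa=1+\eta$.

\begin{lemma}\label{level}
Let $f\ge0$ with $g=\jb v^pf$ bounded. For every $\lambda>0$,
\begin{multline*}
\int_{g>\lambda}Q(f,f)\,dv\le-3\eta\int_{g>\lambda}f\nu_f\,dv+2\int_{g>\kappa\lambda}f\nu_f\,dv\\
+C\iint|v_1-w_1|f_{[\eta\lambda]}(v)f_{[\eta\lambda]}(w)\,dv\,dw .
\end{multline*}
\end{lemma}

\begin{proof}
Fix $v$ with $g(v)>\lambda$ and put $\tilde f=f1_{g\le\kappa g(v)}$. Then
\[
Q^+(f,f)\le Q^+(\tilde f,\tilde f)+2Q^+(f1_{g>\kappa\lambda},f).
\]
The last term has integral $2\int_{g>\kappa\lambda}f\nu_f$ over $\R^3$. Lemma \ref{gain}, with $\kappa g(v)$ in place of $\lambda$, gives
\[
Q^+(\tilde f,\tilde f)(v)\le f(v)\big((1-3\eta)\nu_f+C\,h[f_{[\eta\lambda]}]\big)(v).
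\]
Subtract $f\nu_f$, integrate over $\{g>\lambda\}$, and use $f\le2f_{[\eta\lambda]}$ on that set.
\end{proof}

\section{Local estimates for entropy and moments}\label{s4}

Here $f$ is admissible, $\|f_0\|_p\le A$, and \eqref{standing} holds. Set
\[
C_A=\pi A\int\jb v^{3-p}dv,\qquad E_0=6(C_A+1).
\]
For $\tau\le T$ consider the property
\begin{equation}\label{energy}
\int_{|x-x_0|\le R}\cE(t,x)\,dx\le E_0R\qquad\text{for all }x_0\in\R,\ t\le\tau .
\end{equation}
We first draw consequences from \eqref{energy}. We then use them to prove it with $\tau=T$.

\begin{lemma}[Local entropy and collision number]\label{entropy}
Assume \eqref{energy}, and let $\phi(x)=e^{-|x-x_0|/2L}$ with $x_0\in\R$. Then
\begin{align}
\sup_{t\le\tau}\iint\phi f\log_+f\,dx\,dv+\int_0^\tau\!\!\int\phi D(f)\,dx\,dt&\le C\Lambda^{11/12},\label{ent}\\
\int_0^\tau\!\!\int\phi^2\iint_{|u|\ge1}|u|ff_*\,dv\,dv_*\,dx\,dt&\le C\Lambda^3 .\label{count}
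\end{align}
Moreover, for $\lambda\ge\eta\sqrt M$ and $t\le\tau$,
\begin{equation}\label{small}
\iint\phi\Big(1+\frac TL|v|\Big)f_{[\lambda]}\,dx\,dv\le\varepsilon:=C\Lambda^{-1/24}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\int\phi\,\cE\,dx\le CR$ and $|\phi'|\le\phi/L$. By \eqref{standing} and \eqref{scales},
\[
TR/L\le L,\qquad T^2R/L^2\le\Lambda^{-1/12}.
\]
The continuity equation gives $\iint\phi f\le CL+CTR/L\le CL$.

For the negative part of the entropy we use
\[
f\log_-f\le5f\log\jb v+\jb v^{-5},\qquad\log\jb v\le\log\Lambda+\jb v/\Lambda .
\]
They give $\iint\phi f\log_-f\le CL\log\Lambda$, and the first also gives $\iint\phi|v|f\log_-f\le CR$. Let $S$ be the supremum in \eqref{ent}. Since $\log_+f\le\Lambda$, Cauchy--Schwarz gives $\iint\phi|v|f\log_+f\le C(R\Lambda S)^{1/2}$. We now integrate the identity
\[
\frac d{dt}\iint\phi f\log f+\int\phi D(f)=\iint\phi'v_1f\log f
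\]
and find
\[
S+\int_0^\tau\!\!\int\phi D(f)\le CL\log\Lambda+\frac{CT}L(R\Lambda S)^{1/2}\le\frac S2+C\Lambda^{11/12}.
\]
This is \eqref{ent}.

For \eqref{count} we use the localized Bony functional
\[
\frac12\int\phi(x)\phi(y)\sgn(x-y)(v_1-w_1)f(x,v)f(y,w)\,dx\,dy\,dv\,dw .
\]
It is bounded by $CR^2$. Collisions do not change it, because they conserve mass and momentum. Its derivative is $\int\phi^2\iint u_1^2ff_*+O(R^2/L)$. Hence $\int_0^\tau\!\int\phi^2\iint u_1^2ff_*\le CR^2$.

Next, multiply the elementary inequality
\[
ff_*\le2f'f'_*+3(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}
\]
by $|u|1_{|u|\ge1}1_{|\sigma_1|\ge1/2}$ and integrate. Exchanging primed and unprimed velocities turns the condition $|\sigma_1|\ge1/2$ into $|u_1|\ge|u|/2$. Thus
\[
\iint_{|u|\ge1}|u|ff_*\le C\iint u_1^2ff_*+CD(f),
\]
and \eqref{count} follows.

Finally, where $f_{[\lambda]}>0$ we have $f\ge M^{1/4}$ or $\jb v^p\ge\eta M^{1/4}$. Therefore
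\[
\iint\phi f_{[\lambda]}\le4S/\Lambda+CRM^{-1/(2p)}\le C\Lambda^{-1/12}.
\]
By Cauchy--Schwarz, $\frac TL\iint\phi|v|f_{[\lambda]}\le CT\sqrt R/L\le C\Lambda^{-1/24}$.
\end{proof}

The following proposition is our substitute for finite speed of propagation. Its Step 3 uses angular averaging in Duhamel's formula, an idea from \cite{BCP}.

\begin{proposition}[Local energy bound]\label{moment}
Property \eqref{energy} holds with $\tau=T$.
\end{proposition}

\begin{proof}
At $t=0$ the left side of \eqref{energy} is at most $C_AR$. It is Lipschitz in $t$, uniformly in $x_0$, because the energy flux is bounded by $CM$. So it suffices to assume \eqref{energy} up to a time $\tau$ and to improve $E_0$ to $2e(C_A+1)$. We may take $x_0=0$.

\emph{Step 1: the weight.} Let $q_0=\min\{3,(p-2)/2\}$, so that $2<q_0<p-4$, and let $q=120$. Put
\[
\chi(s)=\frac1{1+s^2},\qquad\theta(s)=\min\{s^q,s^{q_0}\},\qquad\bar v=\max\{|v|,W\},
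\]
\[
\psi(x,v)=U^2\,\theta\Big(\frac{\bar v}U\Big)\,\chi\Big(\frac x{T\bar v}\Big).
\]
Since $|\chi'|\le\chi$,
\begin{equation}\label{transp}
|v_1\partial_x\psi|\le\psi/T,\qquad\psi(x+s v_1,v)\le e\,\psi(x,v)\quad\text{for }|s|\le T .
\end{equation}
At fixed $x$, the ratio $\psi/\bar v^{q_0}$ is nondecreasing in $\bar v$, and $\psi/\bar v^{q+2}$ is nonincreasing. In particular $\psi'+\psi'_*\le C\psi$ when $|v_*|\le|v|$.

Suppose that $|v_*|\le\beta|v|$ and $W\le\beta|v|$ for a small $\beta$. Then $\overline{v'}\le(z+\beta)|v|$ with $z=\frac12|v/|v|+\sigma|$, and $z^2$ is uniformly distributed on $[0,1]$. Hence
\[
\int(\psi'+\psi'_*)\,d\sigma\le2\psi\int\max\{(z+\beta)^{q_0},(z+\beta)^{q+2}\}\,d\sigma .
\]
As $\beta\to0$ the factor multiplying $\psi$ tends to $4/(q_0+2)<1$. We fix $\beta<1/2$ so that such pairs satisfy the Povzner inequality
\begin{equation}\label{povz}
\int\Delta\psi\,d\sigma\le-c\,\psi .
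\end{equation}

\emph{Step 2: the moment inequality.} Divide the set $\{|v_*|\le|v|\}$ into
\[
\cR_1=\{|v|\ge W/\beta,\ |v_*|\le\beta|v|\},\qquad\cR_2=\{|v|<W/\beta,\ |u|\ge1\},
\]
and the remainder $\cR_3$. Let $\Omega(v)=\min\{1,e^{|v|-W}\}$. On $\cR_3$, either $|u|<1$, or $|v|\ge W/\beta$ and $|v_*|>\beta|v|$. In both cases
\begin{equation}\label{R3}
\jb v\le C\jb{v_*},\qquad\Omega(v')\le e\,\Omega(v).
\end{equation}
Define
\begin{align*}
Y_j&=\int_0^\tau\!\!\int\!\!\iint_{\cR_j}ff_*\jb v\psi\,dv\,dv_*\,dx\,dt\quad(j=1,2),\\
Y_3&=\int_0^\tau\!\!\int\!\!\iint_{\cR_3}ff_*\jb v\Omega\psi\,dv\,dv_*\,dx\,dt .
\end{align*}
Note that $W/U\le\Lambda^{-1/12}$. On $\cR_2$ we have $\jb v\psi\le CWU^2\Lambda^{-10}\chi(\beta x/TW)$. Summing \eqref{count} over intervals of length $L$ gives
\begin{equation}\label{Y2}
Y_2\le CWU^2\Lambda^{-10}(1+TW/L)\Lambda^3\le1 .
\end{equation}
Also, since $q_0<p-4$,
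\[
\iint f_0\psi\le CT\Big(WU^2\Lambda^{-10}+\int\jb v^{q_0+1-p}dv\Big)\le CT .
\]
If a pair in $\cR_3$ has $|v|\le W-1$, then all four speeds are at most $W$, and $\Delta\psi=0$. Otherwise $\Omega(v)\ge1/e$. Test \eqref{BE} with $e^{-t/T}\psi$ and use \eqref{weak}, \eqref{transp} and \eqref{povz}. Since $|u|\ge c\jb v$ on $\cR_1$, we obtain
\begin{equation}\label{Y1}
Y_1\le C(T+Y_2+Y_3).
\end{equation}

\emph{Step 3: collisions between two fast particles.} The part of $Y_3$ with $|v|\le W/2$ is at most $CT^2WU^2M^2e^{-W/2}\le1$. By \eqref{R3}, it follows that
\[
Y_3\le1+C\int_0^\tau\!\!\iint f\,a\,\cE\,dx\,dv\,dt,\qquad a(x,v)=1_{|v|>W/2}\frac{\Omega\psi}{|v|}.
\]
Dropping the loss term in Duhamel's formula and using Lemma \ref{gain} near $s=t$, we have
\[
f(t,x,v)\le A\jb v^{-p}+CM^{-2}\jb v^{1-p}+\int_0^{(t-M^{-4})_+}Q^+(f,f)(s,x-(t-s)v_1,v)\,ds .
\]
By \eqref{energy}, $\int a\,\cE\,dx\le C|v|^{q_0-1}(R+T|v|)$. For $|v|>W/2$ the factor $R+T|v|$ is at most $C|v|^2$, and also at most $CR|v|$. So the first two terms contribute at most $CT$.

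In the third term put $y=x-(t-s)v_1$ and pass to the weak form of $Q^+$. Its contribution equals
\[
2\int_0^\tau\!\!\int\!\!\iint_{|v_*|\le|v|}(ff_*)(s,y)\int_{s+M^{-4}<t<\tau}|u|\int a(x',v')\,\cE(t,x')\,d\sigma\,dt\;dv\,dv_*\,dy\,ds,
\]
where $x'=y+(t-s)v'_1$. Since $|v'|\le\sqrt2|v|$, the integrand vanishes unless $|v|\ge W/3$. By \eqref{transp} and the monotonicity of $\psi/\bar v$,
\[
a(x',v')\le C\,\psi(y,v)/|v| .
\]
On $\cR_3$ this bound holds with an extra factor $\Omega(v)$, by \eqref{R3}. The point $x'$ is uniformly distributed on an interval of length $(t-s)|u|\le2T|v|$. Thus \eqref{energy} gives
\[
|u|\int\cE(t,x')\,d\sigma\le\frac{C(R+T|v|)}{t-s}.
\]
The integral of $1/(t-s)$ is at most $\log(TM^4)\le5\Lambda$. Altogether,
\[
Y_3\le CT+C\Lambda\Big(\frac R{W^2}+\frac TW\Big)(Y_1+Y_2+Y_3)\le CT+C\Lambda^{-1/6}(Y_1+Y_2+Y_3).
\]
With \eqref{Y2} and \eqref{Y1} this yields $Y_1+Y_3\le CT$.

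\emph{Step 4: the energy.} Let
\[
\tilde\psi(x,v)=\jb v^2\chi\Big(\frac x{T\max\{|v|,U\}}\Big).
\]
Then $|v_1\partial_x\tilde\psi|\le\tilde\psi/T$ and $\iint f_0\tilde\psi\le C_AR$. Consider a pair with $|v_*|\le|v|$. If $|v|\le U/\sqrt2$, conservation of energy gives $\Delta\tilde\psi=0$. Otherwise the pair lies in $\cR_1\cup\cR_3$, we have $\Omega(v)=1$, and $\Delta\tilde\psi\le C\tilde\psi\le C\psi$. Consequently, for $t\le\tau$,
\[
\iint f(t)\tilde\psi\le e\big(C_AR+C(Y_1+Y_3)\big)\le e(C_A+1)R .
\]
Since $\tilde\psi\ge\jb v^2/2$ for $|x|\le R$, this is the required improvement.
\end{proof}

\section{Proof of global existence and propagation of tails}\label{s5}

\begin{proof}[Proof of Proposition \ref{apriori}]
Assume \eqref{standing}. By Proposition \ref{moment}, estimate \eqref{small} holds on $[0,T]$.

\emph{Step 1: level sets.} Fix $x_0$. Let $\varphi(x)=e^{-|x-x_0|/M^3}$ and $g=\jb v^pf$. For $\lambda\ge A$ we have $f_{[\lambda]}(0)=0$ and
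\begin{equation}\label{trunc}
(\partial_t+v_1\partial_x)f_{[\lambda]}=1_{g>\lambda}Q(f,f).
\end{equation}
Define
\begin{align*}
Z_\lambda&=\sup_{t\le T}\iint\varphi f_{[\lambda]}+\int_0^T\!\!\iint_{g>\lambda}\varphi f\nu_f,&
K_\lambda&=\int_0^T\!\!\iint_{g>\lambda}\varphi|Q(f,f)|,\\
X_\lambda&=\int_0^T\!\!\int\varphi\iint|v_1-w_1|f_{[\lambda]}(v)f_{[\lambda]}(w),&
P_\lambda&=\int_0^T\!\!\iint|\varphi'||v|f_{[\lambda]} .
\end{align*}
The bound $g\le M$ shows that $Z_\lambda\le CTM^5$, and that $Z_\lambda=0$ for $\lambda\ge M$. Splitting at $|v|=M^2$ and using $p>6$, we get
\begin{equation}\label{P}
P_\lambda\le TM^{-1}Z_\lambda+CTM^{-3}.
\end{equation}
Since $|Q|\le Q+2f\nu_f$, integrating \eqref{trunc} against $\varphi$ gives
\begin{equation}\label{K}
K_\lambda\le CZ_\lambda+CTM^{-3}.
\end{equation}
The same identity, combined with Lemma \ref{level}, gives
\begin{equation}\label{Z}
Z_\lambda\le C\big(Z_{\kappa\lambda}+X_{\eta\lambda}+TM^{-3}\big).
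\end{equation}

\emph{Step 2: interaction.} Let $\lambda\ge\eta\sqrt M$, $F=f_{[\lambda]}$ and $\zeta(z)=\frac12\sgn(z)e^{-|z|/L}$. Then $\zeta'=\delta_0-|\zeta|/L$. Consider the weighted version of the functional in \cite[Lemma 2.2]{Zh},
\[
\mathcal G(t)=\int\varphi(x)\zeta(x-y)\sgn(v_1-w_1)F(x,v)F(y,w)\,dx\,dy\,dv\,dw .
\]
Differentiate it using \eqref{trunc}, and integrate over $[0,T]$. The Dirac mass produces $X_\lambda$. For the other terms we use
\[
\varphi(x)|\zeta(x-y)|\le\min\{\varphi(x),\varphi(y)\}\,e^{-|x-y|/2L},
\]
which allows us to apply \eqref{small} in either pair of variables. The boundary term is then at most $\varepsilon Z_\lambda$, and the two collision terms are at most $2\varepsilon K_\lambda$ together. The remaining transport terms carry a factor $C(|v|+|w|)/L$, so their time integral is at most $C\varepsilon Z_\lambda$. Hence
\[
X_\lambda\le C\varepsilon Z_\lambda+CTM^{-3}.
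\]
Inserting this in \eqref{Z}, we find
\begin{equation}\label{rec}
Z_\lambda\le C_1\big(Z_{\kappa\lambda}+\varepsilon Z_{\eta\lambda}+TM^{-3}\big)\qquad\text{for }\lambda\ge\sqrt M .
\end{equation}

Fix $k\ge16$ with $C_1\kappa^{-k}\le1/4$. Then take $\Lambda_0$ so large that $C_1\varepsilon\eta^{-k}\le1/4$. Let $Z^*=\sup_{\lambda\ge\sqrt M}(\lambda/M)^kZ_\lambda$, which is finite. Multiply \eqref{rec} by $(\lambda/M)^k$ for $\lambda\le M$, and use the crude bound on $Z_{\eta\lambda}$ when $\eta\lambda<\sqrt M$. This gives
\[
Z^*\le\tfrac12Z^*+CTM^{5-k/2}+C_1TM^{-3}.
\]
Thus $Z^*\le CTM^{-3}$. By \eqref{P} and \eqref{K},
\begin{equation}\label{top}
Z_{\eta M}+P_{\eta M}+K_{\eta M}\le CTM^{-3}.
\end{equation}

\emph{Step 3: characteristics.} Now let $F=f_{[\eta M]}$. We claim that, for almost every $(x,v)$,
\begin{equation}\label{line}
\int_0^Th[F](t,x+tv_1,v)\,dt\le CTM^{-3}.
\end{equation}
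If $|v|>M^2$, then directly $h[F]\le CM\int_{\jb w\ge\eta M^2}\jb w^{1-p}dw\le CM^{-3}$.

If $|v|\le M^2$ and $|x-x_0|\le1$, differentiate in time the quantity
\[
\frac12\iint\varphi(y)\sgn(y-x-tv_1)\sgn(w_1-v_1)F(t,y,w)\,dy\,dw .
\]
We obtain
\[
\int_0^T\varphi(x+tv_1)\int|w_1-v_1|F(t,x+tv_1,w)\,dw\,dt\le Z_{\eta M}+P_{\eta M}+K_{\eta M}.
\]
Here $\varphi(x+tv_1)\ge1/2$. Since $x_0$ is arbitrary, \eqref{top} proves \eqref{line}.

By Lemma \ref{gain}, along each such characteristic,
\[
\frac d{dt}g\le\big((1-4\eta)M-g\big)\nu_f+CM\,h[F].
\]
Therefore $g\le\max\{A,(1-4\eta)M\}+CTM^{-2}\le(1-\eta)M$ on $[0,T]$. This contradicts the definition of $M$.
\end{proof}

To pass to the limit we need a local Gronwall estimate.

\begin{lemma}\label{gron}
Let $p>6$. Suppose that $d\ge0$ and $\|d(t)\|_p\le B$ on $[0,T]$, and that in the weak sense, with initial value $d(0)$,
\[
\partial_t\int\jb v^2d\,dv+\partial_x\int v_1\jb v^2d\,dv\le B\int\jb v^2d\,dv .
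\]
Then for $\rho\ge1$ the quantity $y_\rho=\iint e^{-|x|/\rho}\jb v^2d\,dx\,dv$ satisfies
\[
y_\rho(t)\le e^{(B+1)t}\big(y_\rho(0)+C_pBt\,\rho^{6-p}\big).
\]
In particular $d=0$ if $d(0)=0$.
\end{lemma}

\begin{proof}
The flux term is at most $\rho^{-1}\iint e^{-|x|/\rho}\jb v^3d$. Splitting at $\jb v=\rho$ bounds it by $y_\rho+C_pB\rho^{6-p}$. For the last assertion let $\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (a)]
For two bounded solutions $f,\tilde f$, put $\delta f=f-\tilde f$ and $\bar f=f+\tilde f$. Then
\[
Q(f,f)-Q(\tilde f,\tilde f)=Q^+(\delta f,\bar f)-\tfrac12\big(\delta f\,\nu_{\bar f}+\bar f\,\nu_{\delta f}\big).
\]
As in \cite{DB}, conservation of energy gives
\[
\int\jb v^2\sgn(\delta f)\big(Q(f,f)-Q(\tilde f,\tilde f)\big)\le\iint|u||\delta f|\bar f_*\jb{v_*}^2\le C\|\bar f\|_p\int\jb v^2|\delta f| .
\]
So Lemma \ref{gron} applies to $d=|\delta f|$, which proves uniqueness.

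For existence, let $f_0^n$ be the $2n$-periodic function that equals $f_01_{|v|\le n}+n^{-1}e^{-|v|^2}$ for $|x|<n$. Then $\|f_0^n\|_p\le A$ with $A$ independent of $n$. We use Zhu's result \cite[Theorem 1.1 and Corollary 1.2]{Zh}: for every $p'>6$, a nonnegative datum of period at least $1$ with finite norm $\|\cdot\|_{p'}$ has a global periodic solution for which this norm is locally bounded in time. Together with uniqueness, it provides admissible solutions $f^n$ with data $f^n_0$.

By Proposition \ref{apriori}, the $f^n$ satisfy \eqref{bound} uniformly in $n$. Apply Lemma \ref{gron} to $|f^n-f^m|$, let $n,m\to\infty$, and then let $\rho\to\infty$. This shows that $\jb v^2f^n$ is a Cauchy sequence in $L^1(I\times\R^3)$ for every bounded interval $I$, uniformly on finite time intervals. By the uniform bound, the collision terms converge in $L^1_{loc}$. The limit is a bounded solution with datum $f_0$, and it satisfies \eqref{bound}.
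\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (b)]
Take $p=7$ and $M=\sup_{t\le T}\|f(t)\|_7$. Define $f^0=0$ and
\[
(\partial_t+v_1\partial_x+\nu_f)f^{j+1}=Q^+(f^j,f^j),\qquad f^{j+1}(0)=f_0 .
\]
The sequence increases to some $\underline f\le f$. The difference $d=f-\underline f$ satisfies
\[
(\partial_t+v_1\partial_x)d\le2Q^+(d,f)-d\,\nu_f .
\]
The integral of the right side against $\jb v^2$ is $\iint|u|\,d\,f_*\jb{v_*}^2$. Hence $d=0$ by Lemma \ref{gron}, and it suffices to bound the $f^j$.

Let $0<\alpha_1\le\alpha_0/2$, and set
\[
\alpha(t)=\alpha_1\Big(1-\frac t{2T}\Big),\qquad\lambda(t)=e^{Nt}\|e^{\alpha_0\jb v^s/2}f_0\|_7,\qquad G^j=e^{\alpha(t)\jb v^s}f^j .
\]
Suppose that $\jb v^7G^j\le\lambda$. Then $G^j\le(1+\eta)f$ outside the set $\{\alpha_1\jb v^s\ge\log(1+\eta)\}$. On that set, $\int\jb vG^j\,dv\le C\lambda(T)\alpha_1^{3/s}$. Since $\jb v^s\le\jb{v'}^s+\jb{v'_*}^s$, Lemma \ref{gain} gives
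\[
\jb v^7e^{\alpha\jb v^s}Q^+(f^j,f^j)\le\jb v^7Q^+(G^j,G^j)\le\lambda\big(\nu_f+C_2M+C_2\lambda(T)\alpha_1^{3/s}\jb v\big)
\]
with an absolute constant $C_2$. Choose $N=C_2M$. Since $3/s>1$, we can then choose $\alpha_1$ with $C_2\lambda(T)\alpha_1^{3/s}\le\alpha_1/2T$. It follows that
\[
\Big(\partial_t+v_1\partial_x+\nu_f+\frac{\alpha_1}{2T}\jb v^s\Big)\big(\jb v^7G^{j+1}-\lambda\big)\le0 .
\]
Thus $\jb v^7G^{j+1}\le\lambda$. By induction, (b) holds with $\alpha=\alpha_1/2$ and $B=\lambda(T)$.
\end{proof}

\section{Proof of almost sure existence in three variables}\label{s6}

\begin{proof}[Proof of Theorem \ref{random}]
We use the periodic DiPerna--Lions theorem \cite{DL,DL2,BGL}. On a torus, each datum $g_0\ge0$ with $\int\cH(g_0)\,dx<\infty$ has a global solution $g$ such that
\begin{equation}\label{H}
\int\cH(g(t))\,dx+\int_0^t\!\!\int D(g)\,dx\,ds\le\int\cH(g_0)\,dx .
\end{equation}
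Let $\mathcal Q_n=(-n/2,n/2)^3$. The set of such data on $\mathcal Q_n$ is separable for the distance
\[
\|g_0-\tilde g_0\|_{L^1}+\Big|\int\cH(g_0)\,dx-\int\cH(\tilde g_0)\,dx\Big| .
\]
Fix a dense sequence, and for each of its members one periodic solution satisfying \eqref{H}.

Let $\xi$ be uniformly distributed on $\mathcal Q_1$ and independent of $f_0$. Let $g_n$ be the solution attached to the first member of the sequence that lies within $1/n$ of $f_0(\cdot+n\xi)|_{\mathcal Q_n}$. This choice is measurable. Put $f_n(t,x,v)=g_n(t,x-n\xi,v)$. Almost surely the cubes $n\xi+\mathcal Q_n$ exhaust $\R^3$, so $f_n(0)\to f_0$ in $L^1_{loc}$.

By translation invariance, $f_0(\cdot+n\xi)$ has the law of $f_0$ and is independent of $\xi$. So $g_n$ is independent of $\xi$, and taking the expectation in $\xi$ at a fixed $x$ averages over the torus. By \eqref{H},
\[
\mathbb E\int_0^\infty\!\!\int e^{-t-|x|}\big(\cH(f_n)+D(f_n)\big)\,dx\,dt\le C\Big(1+\mathbb E\int_{[0,1]^3}\cH(f_0)\,dx\Big).
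\]
By Fatou's lemma, for almost every $(f_0,\xi)$ the integral on the left is bounded along a subsequence. Lemma \ref{stab} then provides a solution with datum $f_0$ as a weak limit. It inherits the weighted bound on $\cH$ by convexity. Fubini's theorem removes the auxiliary variable $\xi$.
\end{proof}

\appendix
\section{}

The argument below is that of DiPerna and Lions \cite{DL}; see also \cite[Section 5.3]{CIP}. We include it because our bounds are only local in space and integrated in time.

\begin{lemma}[Local weak stability]\label{stab}
Let $f_n$ be DiPerna--Lions solutions with $f_n(0)\to f_0$ in $L^1_{loc}$. Suppose that $\cH(f_n)+D(f_n)$ is bounded in $L^1_{loc}([0,\infty)\times\R^3)$. Then a subsequence converges weakly in $L^1_{loc}$ to a DiPerna--Lions solution with datum $f_0$.
\end{lemma}

\begin{proof}
We extract subsequences without comment. Write $\nu_n=\nu_{f_n}$, $Q_n^+=Q^+(f_n,f_n)$ and $a_n=\int\jb vf_n\,dv$. The entropy bound controls $f_n(\jb v^2+|\log f_n|)$ locally in $(t,x)$. So $\jb vf_n\rightharpoonup\jb vf$ weakly in $L^1$, locally in $(t,x)$, and the $\nu_n$ are locally uniformly integrable.

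For $\delta>0$ the function $g_n=f_n/(1+\delta f_n)$ satisfies
\begin{equation}\label{ren}
(\partial_t+v\cdot\nabla_x+\nu_n)g_n=\frac{Q_n^+}{(1+\delta f_n)^2}+\delta\nu_ng_n^2 .
\end{equation}
For every $N>1$ we have $Q_n^+\le Nf_n\nu_n+d_n/\log N$, where $d_n\ge0$ and $\int d_n\,dv=4D(f_n)$. Hence the right side of \eqref{ren} and the term $\nu_ng_n$ are weakly compact in $L^1_{loc}$.

The averaging lemma \cite{DL,CIP} states that, if $g_n$ and $(\partial_t+v\cdot\nabla_x)g_n$ are weakly compact in $L^1_{loc}$, then $\int g_n\phi\,dv$ is strongly compact in $L^1$ for each bounded, compactly supported $\phi(t,x,v)$. Moreover $\int\jb v(f_n-g_n)\,dv\to0$ in $L^1_{loc}$ as $\delta\to0$, uniformly in $n$. It follows that
\[
\int f_n\phi\,dv\to\int f\phi\,dv\quad\text{in }L^1_{loc}\qquad\text{whenever }|\phi|\le C\jb v .
\]
In particular $a_n\to a=\int\jb vf\,dv$ and $\nu_n\to\nu_f$, in $L^1_{loc}$ and almost everywhere. Also $\int_s^t\nu_n^\sharp\to\int_s^t\nu_f^\sharp$ on almost every characteristic.

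For bounded, compactly supported $\phi$,
\[
\int\frac{Q_n^+\phi}{1+a_n}\,dv=\int f_n\phi_n\,dv,\qquad\phi_n=\frac1{1+a_n}\iint|u|f_n(v_*)\phi(v')\,d\sigma\,dv_* .
\]
The $\phi_n$ are bounded by $C\jb v$ and converge locally in measure. Therefore
\begin{equation}\label{Qlim}
\frac{Q_n^+}{1+a_n}\rightharpoonup\frac{Q^+(f,f)}{1+a}\qquad\text{weakly in }L^1_{loc}.
\end{equation}

In \eqref{mild} for $f_n$, bound $Q_n^+$ from below by $\min\{1+a_n,N\}\,Q_n^+/(1+a_n)$. Let $n\to\infty$ and then $N\to\infty$. This gives \eqref{mild} for $f$ with the sign $\ge$. In the same way $f^\sharp e^{\int_0^t\nu_f^\sharp}$ is essentially nondecreasing in $t$, so $f^\sharp$ is locally bounded on almost every characteristic.

For the opposite sign, let $g^\delta$ be the weak limit of $g_n$. Then $g^\delta\uparrow f$ along a sequence $\delta\downarrow0$. By \eqref{Qlim}, the weak limit of the first term on the right of \eqref{ren} is at most $Q^+(f,f)$. Since $\delta g_n^2\le f_n-g_n$, the limit of the second is at most $\nu_f(f-g^\delta)$. Passing to the limit in the exponential form of \eqref{ren}, we see that $(g^\delta)^\sharp$ is at most the right side of \eqref{mild} plus
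\[
\int_0^t\nu_f^\sharp\,(f-g^\delta)^\sharp\,ds .
\]
This integral tends to zero with $\delta$ by dominated convergence.
\end{proof}

\end{document}
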